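\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\C{{\bf C}}\def\P{{\bf P}}\def\G{{\bf G}}\def\V{{\bf V}}
\def\cO{\mathscr O}\def\cE{\mathscr E}\def\cG{\mathscr G}\def\cH{\mathscr H}
\def\cP{\mathscr P}\def\cX{\mathscr X}\def\cC{\mathscr C}
\def\lll{{\mathsf l}}\def\mm{{\mathsf m}}
\def\fs{\mathfrak s}\def\fh{\mathfrak h}
\def\phi{\varphi}
\def\hk{hyper-K\"ahler}
\def\KK{\mathrm{K3}}\def\OG{\mathrm{OG10}}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\im}{Im}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
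\newtheorem{prop}[lemm]{Proposition}

\title[Principally polarized hyper-K\"ahler manifolds]{Classifying hyper-K\"ahler manifolds with a principally polarized isotropic class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a \hk\ manifold of dimension $2n$ with integral degree-2 classes $\lll$ and $\mm$ such that $\lll^{2n}=0$ and $\lll^n\mm^n=n!$ is of $\KK^{[n]}$ or $\OG$ deformation type. For $n=2$, this is a theorem of Debarre, Huybrechts, Macr\`i, and Voisin. We make no assumption on the dimension or on the Betti numbers.

The recent solution of the SYZ conjecture reduces the problem to the study of a principally polarized Lagrangian fibration. We control its fibers in codimension two and compute the heights of its sections over a line. This determines a root system, from which we recover either a K3 surface or a cubic fourfold.
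\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties are complex. By a \hk\ manifold, we mean a simply connected compact K\"ahler manifold whose holomorphic 2-forms are the multiples of one symplectic form. The known deformation types in dimension $2n\ge4$ are $\KK^{[n]}$, generalized Kummer, $\mathrm{OG6}$, and $\OG$, and one would like to recognize them from topological data.

Let $X$ be a \hk\ manifold of dimension $2n$ and let $\lll,\mm\in H^2(X,\Z)$, with $\int_X\lll^{2n}=0$. The number
\[
a\coloneqq\frac1{n!}\int_X\lll^n\mm^n
\]
is an integer (\cite[Lemma~2.2]{DHMV}). When $\lll$ is the hyperplane class of a Lagrangian fibration, its smallest positive value $a=1$ corresponds to principally polarized fibers. Debarre, Huybrechts, Macr\`i, and Voisin settled this case in dimension 4.

\begin{theo}[{\cite[Theorem~1.5]{DHMV}}]
If $n=2$ and $a=1$, the manifold $X$ is of $\KK^{[2]}$ deformation type.
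\end{theo}

They also observed that $a=1$ occurs for the types $\KK^{[n]}$ and $\OG$ (\cite[Section~3.3]{DHMV}). Our main result is that it occurs for no other type.

\begin{theo}\label{main}
Let $X$ be a \hk\ manifold of dimension $2n$. There exist classes $\lll,\mm\in H^2(X,\Z)$ such that
\[
\int_X\lll^{2n}=0\quad\text{and}\quad\int_X\lll^n\mm^n=n!
\]
if and only if $X$ is of $\KK^{[n]}$ deformation type, or $n=5$ and $X$ is of $\OG$ deformation type.
\end{theo}

Two \hk\ manifolds of dimension $2n$ have the same \emph{numerical type} if their groups $H^2(-,\Z)$, with the forms $\alpha\mapsto\int\alpha^{2n}$, are isomorphic. The following consequence was conjectured for $n=2$ by O'Grady (\cite{OG}) and proved in that case in \cite{DHMV}.

\begin{coro}\label{numerical}
A \hk\ manifold of $\KK^{[n]}$ (resp.\ $\OG$) numerical type is of $\KK^{[n]}$ (resp.\ $\OG$) deformation type.
\end{coro}

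Three theorems from 2026, at present available as preprints, reduce Theorem~\ref{main} to a statement about fibrations: the SYZ conjecture (\cite{EM,OA1}), the fact that the base is $\P^n$ (\cite{OA2}), and the primitivity of the hyperplane class (\cite{KOS,KV}). We use them only in Section~\ref{sec:proofs}. The bulk of the article is the proof of the following result, which does not depend on them.

\begin{theo}\label{structure}
Let $X$ be a projective \hk\ manifold of dimension $2n\ge4$ with a Lagrangian fibration $f\colon X\to\P^n$. Set $\lll\coloneqq c_1(f^*\cO(1))$ and assume $\NS(X)=\Z\lll\oplus\Z\mm$, with $\int_X\lll^n\mm^n=n!$. Then $X$ is birational over $\P^n$
\begin{enumerate}[{\rm (a)}]
\item either to the relative Jacobian $\Pic^{n-1}$ of a complete linear system of curves of genus $n$ on a K3 surface;
\item or, for $n=5$, to the family of intermediate Jacobians of the hyperplane sections of a smooth cubic fourfold.
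\end{enumerate}
\end{theo}

Markushevich (\cite{Mark}) and Sawon (\cite{Saw2}) obtained the first conclusion for certain fibrations assumed from the start to be compactified Jacobians. The work closest to ours is that of Fu, Wang, and Zheng, who proved that $b_2(X)=23$ characterizes the $\KK^{[n]}$ type for $n=2$, $n=3$, and $n\ge10$ (see \cite{FWZ1,FWZ2} and the references in \cite{FWZ2}). The framework of Section~\ref{sec:roots} appears in \cite{FWZ2}, for $n\ge6$ and $b_2\ge7$: the finite monodromy group attached to lines in the base, its irreducibility, the roots coming from tangent lines, and the conormal property of evaluation maps. So does the idea of recovering a surface from a family of curves obtained by evaluation. A related approach to classification is outlined in the report \cite{JS}, which also discusses the example of cubic fourfolds. We prove what we need of this framework. What we add is the analysis of the fibers in codimension 2 (Proposition~\ref{codim2}) and two exact formulas (Propositions~\ref{height} and~\ref{class}). They remove the hypotheses on $n$ and $b_2$ and allow us to treat the exceptional root systems.

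Here is an outline of the proof. The theta divisors of the fibers form a divisor $\Theta\subset X$, which is ruled by curves that map isomorphically onto lines. The sections of $f$ over a general line give rise to an irreducible root lattice of type $A$, $D$, or $E$, and the ruling defines a weight of square $(n-1)/2$. Each weight also defines a curve in the general fiber, whose class we compute. There are three cases.
\begin{itemize}
\item In type $A$, we find a curve of minimal class. The fibers are Jacobians and the curves sweep out a K3 surface (Section~\ref{sec:A}).
\item In type $D$, we find a curve of twice the minimal class. The fibers are Prym varieties, and the weight of the ruling is too short to sweep out a divisor. This case does not occur (Section~\ref{sec:D}).
\item In type $E$, we show that $n=5$ and that $\Theta$ has multiplicity 3 along a section. Its tangent cones are the hyperplane sections of a cubic fourfold (Section~\ref{sec:E}).
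\end{itemize}
The case $a>1$ is not treated here; see Section~\ref{sec:further}.

\section{Review of Lagrangian fibrations}\label{sec:review}

In Sections~\ref{sec:review} to~\ref{sec:E}, the fibration $f\colon X\to B\coloneqq\P^n$ satisfies the hypotheses of Theorem~\ref{structure}. We write $\sigma$ for the symplectic form, $X_Z$ for the scheme $f^{-1}(Z)$, and $\Omega_x$ for the cotangent space to $B$ at $x$.

\subsection{The theta divisor}\label{sec:theta}

By \cite{Mat1,Mat2}, the morphism $f$ is flat, all components of all its fibers are Lagrangian, and $R^if_*\cO_X\simeq\Omega^i_B$. Being locally free, these sheaves commute with base change. The critical values of $f$ form a hypersurface $\Delta$ (\cite[Proposition~3.1]{HO}). We let $\V$ be the local system $R^1f_*\Q$ on $B\smallsetminus\Delta$.

By \cite[Theorem~3.1 and Section~3.2]{DHMV}, the group $\NS(X)$ has a basis $(\lll,\theta)$ such that
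\[
q_X(\lll)=0,\qquad q_X(\lll,\theta)=1,\qquad q_X(\theta)=-2,
\]
where $\theta$ is the class of an $f$-ample prime divisor $\Theta$ that cuts out a principal polarization $\Theta_b$ on each smooth fiber $X_b$. Moreover, $\chi(X,M)=\binom{q_X(M)/2+n+1}{n}$ for all line bundles $M$. Comparing the terms of degree $2n-2$ with the Hirzebruch--Riemann--Roch formula, we get
\begin{equation}\label{c2}
\int_Xc_2(X)\,\lll^{n-1}\theta^{n-1}=6(n+3)(n-1)!.
\end{equation}
For this Riemann--Roch polynomial, Beckmann and Song (\cite[Example~2.10]{BS}) proved
\begin{equation}\label{b2}
b_2(X)\le n+17+\frac{12}{n+1}.
\end{equation}
The image of $H^2(X,\Q)$ in $H^2(X_b,\Q)$ is $\Q\theta$ (\cite[Section~3]{DHMV}). By the invariant cycle theorem, $\theta$ spans the invariants of $\bigwedge^2\V$, and $\V$ has no nonzero invariants.

Finally, a dense open subset of $\Theta$ is a $\P^1$-bundle whose fibers $R$ have class $q_X(\theta,\bullet)$ (\cite[Corollary~3.6]{Mar1}, \cite[Section~3.2]{DHMV}). We call these fibers the \emph{ruling curves}. They satisfy
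\begin{equation}\label{ruling}
\lll\cdot R=1,\qquad\Theta\cdot R=-2,
\end{equation}
so they are sections of $f$ over lines.

\subsection{Hamiltonian flows}\label{sec:flows}

Via $\sigma$, the elements of $\Omega_x$ define commuting vector fields on $X_x$. Let $G_x\subset\Aut(X_x)$ be the group of their flows. The Lie algebra of the stabilizer of $y\in X_x$ is
\[
\fs_y\coloneqq\Ker(df_y^*)\subset\Omega_x.
\]
Let $\Lambda\subset T^*B$ be the set of covectors whose time-one flow is the identity. The next lemma is well known in various forms (see for example \cite{dCKS}).

\begin{lemm}\label{group}
The group $G_x$ is a connected commutative algebraic group with Lie algebra $\Omega_x$. It acts on $X_x$ with affine stabilizers, and freely on the smooth locus. If $x$ is a general point of a subvariety $Z\subset B$, the Lie algebra $\fh_x$ of its maximal connected affine subgroup $H_x$ is conormal to $Z$.
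\end{lemm}

\begin{proof}
Contraction with $\theta$ gives a map $\Omega^1_B\to R^1f_*\cO_X\simeq\Omega^1_B$. It is generically invertible and its determinant is constant, so it is invertible. Hence $\Omega_x\to H^0(X_x,T_{X_x})$ is injective and the flow map $T^*B\to\Aut(X/B)$ is an immersion. Its image lies in the closure of the abelian scheme of translations, which has dimension $2n$. The germ of $T^*B$ at $(x,0)$ is thus a germ of the normalization of that closure. The Zariski closure of $G_x$ therefore has dimension $n$ and equals $G_x$. Stabilizers are affine because an anti-affine group that fixes a point acts trivially on all its infinitesimal neighborhoods, hence on the connected scheme $X_x$.

Let $s$ be a local section of $f$ through a smooth point of $X_x$. Flowing $s$ gives an \'etale map from $T^*B$ to $X$, defined near $x$. A covector whose flow fixes $s(x)$ therefore extends to a 1-form whose flow fixes $s$. This flow is trivial on the smooth fibers, hence everywhere. This proves freeness. It also shows that $\Lambda$ is \'etale over $B$ near $x$.

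For the last statement, resolve a component of $X_Z$ and let $F$ be its fiber over $x$. Since $\sigma$ vanishes on $F$, its contraction with lifts of $w\in T_xZ$ is a holomorphic 1-form on $F$. This form vanishes on the general $H_x$-orbits, which are rational. Its value on $\xi\in\fh_x$ is $\pm\xi(w)$.
\end{proof}

\subsection{Degrees of invariant subvarieties}

Fix $x$, write $G$, $H$, $\fh$ for $G_x$, $H_x$, $\fh_x$, and let $A\coloneqq G/H$. Pulling back $\theta$ by the orbit map of an $H$-fixed point gives a polarization $\theta_A$ on the abelian variety $A$. It does not depend on the point, since all orbit maps $G\to X_x$ are homotopic. Set $\chi\coloneqq\chi(A,\theta_A)$. Since $\theta_A$ descends to the orbit,
\begin{equation}\label{stab}
\text{the order of the stabilizer in $A$ of an $H$-fixed point of $X_x$ divides $\chi$.}
\end{equation}

\begin{lemm}\label{degree}
Let $Y\subset X_x$ be an irreducible $G$-stable subvariety of dimension $\dim(A)+k$. It has an equivariant resolution $\widetilde Y=G\times^{H'}S$, where $S$ is smooth, connected, and projective of dimension $k$, and $\Gamma\coloneqq H'/H$ is a finite group of order dividing $\chi^2$, such that
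\[
\frac{\theta^{\dim Y}\cdot Y}{(\dim Y)!}=\frac{\chi}{|\Gamma|}\,\frac{D^k}{k!},\qquad\text{where }D\coloneqq\theta|_S.
\]
If $Y$ is a reduced component of $X_x$, the group $\Gamma$ is trivial and $S$ is a compactification of $H$; if moreover $k=2$, we have $\theta^{n-1}\cdot K_{\widetilde Y}=(n-1)!\,\chi\,(D\cdot K_S)$.
\end{lemm}

\begin{proof}
Take any projective equivariant resolution. The homomorphism $g\mapsto g^*\Theta-\Theta$ induces a map $A\to\Pic^0(\widetilde Y)$. Composing its dual with the Albanese map, we get a morphism $p\colon\widetilde Y\to\widehat A$. It is equivariant when $G$ acts on $\widehat A$ through the isogeny defined by $\pm\theta_A$, whose degree is $\chi^2$. Let $S$ be a connected component of a fiber of $p$ and let $H'$ be its stabilizer.

A splitting of $G\to A$ as real Lie groups gives a covering $A\times S\to\widetilde Y$ of degree $|\Gamma|$. The mixed K\"unneth component $H_1(A)\to H^1(S)$ of the pullback of $\theta$ factors through $p^*H^1(\widehat A)$, hence vanishes. So $\theta$ pulls back to $\theta_A+D$, while $K_{\widetilde Y}$ pulls back to $K_S$. Both formulas follow. A reduced component contains a dense free orbit, which meets $S$ along a copy of $H'$. This copy is irreducible, so $H'=H$.
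\end{proof}

\section{Singular fibers}

\subsection{Codimension one}\label{sec:codim1}

\begin{prop}\label{codim1}
Let $x$ be a general point of a component of $\Delta$. Then $X_x$ is integral, $\dim(H)=1$, and $\chi=1$. The singular locus of $X_x$ is a single orbit, isomorphic to $A$, along which $X_x$ has transverse ordinary nodes or ordinary cusps.
\end{prop}

\begin{proof}
The class of a prime divisor that does not dominate $B$ is a multiple of $\lll$, so this divisor is a pullback from $B$. Hence $X_x$ is reduced. We have $\dim(H)=1$ by Lemma~\ref{group}. Since $\theta^n\cdot X_x=n!$, Lemma~\ref{degree} shows that $X_x$ is irreducible, that $\chi=1$, and that the normalization of $X_x$ is a $\P^1$-bundle $G\times^H\P^1\to A$ whose fibers have $\Theta$-degree 1.

The dualizing sheaf of $X_x$ is generated by an invariant form. The conductor is therefore the sum of the two boundary sections if $H=\G_m$, and twice the boundary section if $H=\G_a$. By~\eqref{stab}, each boundary section maps bijectively onto an orbit. Transversally to such an orbit, $X_x$ is a plane curve whose conductor has colength $2\delta\le2$ in the normalization. So $\delta=1$: we get a node joining the two sections, or a cusp.
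\end{proof}

We set $m_x\coloneqq1$ for a node and $m_x\coloneqq2$ for a cusp, and we record the local structure of $f$. Choose coordinates $(t',t_n)$ at $x$ with $\Delta=\{t_n=0\}$. At a critical point, the commuting functions $t'=(t_1,\dots,t_{n-1})$ are part of a system of Darboux coordinates $(t',p,u,v)$, and $t_n$ does not depend on $p$. After a change of the coordinates $(u,v)$ depending on $t'$, we have
\begin{equation}\label{local}
t_n=uv\qquad\text{or}\qquad t_n=u^2+v^3.
\end{equation}
Choose a sublattice of $\Lambda_x$ that maps isomorphically onto $H_1(A,\Z)$ and extend it to nearby fibers. Its real span defines a compact torus $K$ that acts freely near $X_x$ and preserves $f$. A neighborhood of the singular locus of $X_x$ is diffeomorphic to $K\times\{p=0\}$, and
\begin{equation}\label{torus}
\int_K\theta^{n-1}=(n-1)!.
\end{equation}

The local monodromy $T_x$ of $\V$ is the product of the $m_x$ Picard--Lefschetz transformations attached to $K\times\gamma_i$, where the $\gamma_i$ are the vanishing cycles of~\eqref{local}. By~\eqref{torus}, these are the transvections defined by the $\gamma_i$ and the principal polarization. For a node, $\gamma_1$ generates $\pi_1(H)$; it is primitive in $H_1(X_b,\Z)$ because $\Lambda_x$ is saturated. For a cusp, $\gamma_1$ and $\gamma_2$ span a unimodular plane, on which $T_x$ has order 6. Thus
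\begin{equation}\label{eigen}
\rk(T_x-1)=m_x,\quad\text{and the eigenvalues of $T_x$ belong to }\{1,e^{\pm i\pi/3}\}.
\end{equation}

The next formula is due to Sawon (\cite{Saw1}) when there are only nodes.

\begin{lemm}\label{disc}
For a general line $\ell\subset B$, we have $\sum_{x\in\ell\cap\Delta}m_x=6(n+3)$.
\end{lemm}

\begin{proof}
By~\eqref{local}, the complex $0\to f^*\Omega^1_B\to T_{X_\ell}\to f^*T_\ell$ on $X_\ell$ is exact, and its last cokernel is a line bundle on the critical scheme. Since $\lll^2=0$ on $X_\ell$, the class $c_2(X)|_{X_\ell}=c_2(X_\ell)$ is that of the critical scheme, which consists of the singular loci of the $X_x$, with multiplicities $m_x$. We conclude with~\eqref{c2} and~\eqref{torus}.
\end{proof}

\subsection{The general fiber}

\begin{lemm}\label{irred}
The general fiber $(X_b,\Theta_b)$ is indecomposable and $\V\otimes\C$ is irreducible.
\end{lemm}

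\begin{proof}
The monodromy group is generated by conjugates of the $T_x$ and permutes the indecomposable factors of the very general fiber. If $T_x$ permuted $k\ge2$ factors cyclically, its eigenvalues would contain a coset of the group of $k$th roots of unity, contradicting~\eqref{eigen}. So each factor is invariant. Since $\theta$ spans the invariants of $\bigwedge^2\V$, there is only one factor.

Write $\V\otimes\C$ as a sum of irreducible complex variations of Hodge structure (\cite[Proposition~1.13]{Del}) and assume that there are several summands. Since the invariant alternating form is unique, there are exactly two, both isotropic. The differential of the period map is a symmetric cubic form on $\V^{1,0}\simeq T_B$ (\cite{DM}). It vanishes when two of its arguments lie in the same summand, so it is zero. The monodromy then acts by automorphisms of the polarized fiber, hence is finite. So $T_x$ is of cuspidal type, and the image of $T_x-1$ is a unimodular sub-Hodge structure of rank 2. This contradicts indecomposability.
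\end{proof}

The ruling curves are tangent to the kernel of $\sigma|_\Theta$. Consequently, the Gauss map $\Theta_b\dashrightarrow\P(T_bB)$ sends a general point to the direction of the line $f(R)$, where $R$ is the ruling curve through that point. Since $\Theta_b$ is ample and irreducible, this map is dominant, of degree at most $n!$. Hence a general line is the image of a ruling curve. By specialization, \emph{the fibration $f$ has a section over every line.}

\subsection{Codimension two}

\begin{prop}\label{codim2}
Let $x$ be a general point of a subvariety of $\Delta$ of codimension $2$ in $B$ and let $\ell$ be a general line through $x$.
\begin{enumerate}[{\rm (a)}]
\item Every section of $X_\ell\to\ell$ meets $X_x$ at a point where $f$ is smooth.
\item The singular locus of $X_\ell$ has dimension at most $n-2$ along $X_x$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\fh_\ell\subset\fh$ be the annihilator of $T_x\ell$. A point $y\in X_x$ is singular on $X_\ell$ if and only if $\fs_y\cap\fh_\ell\ne0$. If $y$ lies on a section, then $\fs_y\subset\fh_\ell$. When $\dim(H)\le1$, we have $\fh_\ell=0$ and there is nothing to prove. By Lemma~\ref{group}, we may thus assume $\dim(H)=2$, so that $\fh_\ell$ is a general line in $\fh$.

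\medskip\noindent{\bf Step 1.} \emph{Only finitely many lines in $\fh$ are of the form $\fs_y$.}

Assume the contrary. Then $H$ has uncountably many algebraic subgroups, so $H\simeq\G_a^2$. The points with $\dim(\fs_y)=1$ have orbits of dimension $n-1$. There is therefore a component $Y$ of $X_x$, of multiplicity $m\ge2$, on which $y\mapsto\fs_y$ is a nonconstant rational map to $\P(\fh)$.

We first check that the closure of a general $H$-orbit in $Y$ has $\Theta$-degree 1. Approach $x$ along a curve of general points $x'$ of $\Delta$, and let $\C\xi$ be the limit of the lines $\fh_{x'}$. The fibers $X_{x'}$ are covered by $H_{x'}$-stable rational curves of degree 1. By flatness, $X_x$ is covered by integral rational curves of degree 1 tangent to $\xi$. The vector field $\xi$ has a zero on such a curve, so $\xi\in\fh$. For $y\in Y$ general, we have $\xi\notin\fs_y$, so the curve through $y$ is the closure of $Hy$.

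Take $S$, $\Gamma$, and $D$ as in Lemma~\ref{degree}. After equivariant blow-ups, the orbit closures are the general fibers $F$ of a morphism $S\to C$ onto a smooth curve, and $D\cdot F=1$. Contracting the components of fibers on which $D$ is trivial, we may assume that $S\to C$ is a $\P^1$-bundle. Let $\Sigma$ be its $H$-fixed section and let $e$ be the degree of the stabilizer map $\nu\colon C\to\P(\fh)$. A general element of $\fh$ gives a section of $T_{S/C}$ whose divisor is the sum of $2\Sigma$ and of $e'\ge e$ fibers. Since $c_1(T_{S/C})^2=0$, we get $\Sigma^2=-e'$, hence
\[
D^2=e'+2D\cdot\Sigma\ge e.
\]
Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $C$. The map $\nu$ is $\Gamma$-invariant, so $e\ge|\Gamma/\Gamma_0|$. The group $\Gamma_0$ fixes $\Sigma$ pointwise, so $\chi\ge|\Gamma_0|$ by~\eqref{stab}. Lemma~\ref{degree} now gives
\[
1\ge m\,\frac{\chi D^2}{2|\Gamma|}\ge\frac m2\ge1.
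\]
All these inequalities are equalities. In particular, $X_x=2Y$ and $D\cdot\Sigma=0$. The image of $\Sigma$ is then a point fixed by $H'$, so $|\Gamma|\le\chi=|\Gamma_0|$ and $e=e'=1$. Thus $S$ is the Hirzebruch surface ${\bf F}_1$. Along a general section $C'$ disjoint from $\Sigma$, the spaces $\fs_y$ form a line bundle $\fs=\nu^*\cO(-1)$ of degree $-1$.

On the other hand, near the image of a point of $C'$, the fiber $X_x$ is a divisor with equation $g^2=0$ in a smooth variety defined by $n-1$ coordinates of $f$. The Hessian of $f$ is a canonical map $\fs\to\operatorname{Sym}^2(\Ker df)^\vee$, and it sends a local generator to $2(dg)^2$. Hence $\fs$ is the square of the invertible sheaf on $C'$ locally generated by $dg$. Its degree is even, which is a contradiction.

\medskip
Step 1 proves (a). To prove (b), it remains to show that the fixed locus of $H$ has dimension at most $n-2$.

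\medskip\noindent{\bf Step 2.} \emph{The fiber $X_x$ is reduced and its conductor has $\Theta$-degree at most $6(n-1)!$.}

Since $\ell$ carries a section, (a) shows that $X_x$ has a reduced component. Lemma~\ref{degree} then implies $\chi\le2$. If $\chi=2$, there is no other component. If $\chi=1$, every component has degree at least $n!/2$. In both cases, $X_x$ is generically reduced, hence reduced, and the rational surfaces $(S_i,D_i)$ attached to its components satisfy $\chi\sum_iD_i^2=2$.

The dualizing sheaf of $X_x$ is trivial, so the conductor is an anticanonical divisor on the normalization. Since $D_i$ is nef and big, we have $\chi(S_i,K_{S_i}+D_i)\ge0$, that is, $-K_{S_i}\cdot D_i\le D_i^2+2$. The degree of the conductor, divided by $(n-1)!$, is therefore
\begin{equation}\label{cond}
\chi\sum_i(-K_{S_i}\cdot D_i)\le\chi\sum_i(D_i^2+2)\le6.
\end{equation}

\medskip\noindent{\bf Step 3.} \emph{The fixed locus of $H$ has no component of dimension $n-1$.}

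Assume that $Y_0$ is such a component and set $w\coloneqq\theta^{n-1}\cdot Y_0/(n-1)!$. A transverse slice of $X_x$ at a general point $y\in Y_0$ is a reduced complete intersection curve of embedding dimension 3, hence of multiplicity $\mu\ge4$. Let $(\cO,\mathfrak m)$ be its local ring and let $\delta$ be the length of $\widetilde\cO/\cO$. The ring $\widetilde\cO/\mathfrak m^2\widetilde\cO$ has length $2\mu$, and $\cO/\mathfrak m^2$ has length 4, so
\[
\delta\ge2\mu-4\ge4.
\]
The contribution of $Y_0$ to the left side of~\eqref{cond} is $2\delta w$, so $w\le3/4$. By Lemma~\ref{degree}, this forces $\chi=2$ and $w=1/2$. It follows that $\delta\le6$ and $\mu\le5$.

By Step 2, there is now a single surface $(S,D)$, with $D^2=1$ and $2\le-K_S\cdot D\le3$. By parity, $K_S\cdot D=-3$, so $h^0(S,D)\ge3$. After contracting the curves on which $D$ is trivial, we obtain $(S,D)=(\P^2,\cO(1))$ (\cite[Theorem~1.1]{Fuj}). A prime divisor $G\times^HE$ that dominates $Y_0$ does so with degree $\chi\deg(E)/w=4\deg(E)$. Since $\mu\le5$, there is only one such divisor, $E$ is a line, and the slice has exactly four branches, all smooth.

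The four preimages of $y$ lie on four translates $E_i\subset\P^2_i$ of $E\subset\P^2$. Since $Y_0$ is birationally a family of curves over an abelian variety, it contains a single rational curve through $y$. So the four lines $E_i$ are all identified with the normalization $\P^1$ of this curve. Let $\cE_i\subset T_X|_{\P^1}$ be the image of the ample bundle $T_{\P^2_i}|_{E_i}$. An ample bundle has no nonzero map to $\cO_{\P^1}$, so $\sigma(\cE_i,\cE_j)=0$. The tangent spaces $\cE_i(y)+\Omega_x\cdot y$ to the four branches of $X_x$ are thus mutually orthogonal. They are Lagrangian, so they coincide.

The four branches of the slice are therefore tangent to the same line. Choose coordinates $(z_1,z_2,z_3)$ with $z_2,z_3\in z_1^2\widetilde\cO$. The ring $\widetilde\cO/z_1^3\widetilde\cO$ has length 12, and the image of $\cO$ in it is spanned by $1,z_1,z_1^2,z_2,z_3$. Hence $\delta\ge7$, which is a contradiction.
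\end{proof}

\section{The root system of the fibration}\label{sec:roots}

Let $Z\subset\Delta$ be a closed subset, of codimension at least 2 in $B$, outside of which the description of Section~\ref{sec:codim1} holds. Let $U$ be the set of lines that avoid $Z$ and are transverse to $\Delta$. For $\ell\in U$, the variety $X_\ell$ is smooth and its fibers over $\ell$ are integral.

Fix a general point $b\in B$ and a general plane $P$ through $b$, and let $\cP$ be the pencil of lines in $P$ through $b$. By Kleiman transversality, the lines of $\cP\smallsetminus U$ are of two kinds:
\begin{enumerate}[{\rm (i)}]
\item lines that avoid $Z$ and are simply tangent to $\Delta$ at one point $x$;
\item lines through a point $x\in Z$ to which Proposition~\ref{codim2} applies.
\end{enumerate}
Away from $x$, they avoid $Z$ and are transverse to $\Delta$.

The map $\pi_1(\cP\cap U)\to\pi_1(U)$ is surjective. Indeed, the universal line over $U$ maps smoothly, with connected fibers, onto the complement in $B$ of a subset of codimension at least 2. That complement is simply connected, so the loops of lines through $b$ generate $\pi_1(U)$ (\cite[Lemma~1.5]{Nor}). We then apply Zariski's theorem in $\P(T_bB)$.

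\subsection{Monodromy}

For $\ell\in U$, define a symmetric form on $H^2(X_\ell,\Q)$ by
\[
(u,u')\coloneqq-\frac1{(n-1)!}\int_{X_\ell}uu'\theta^{n-1},
\]
and write $\|u\|^2\coloneqq(u,u)$. We use the same notation for classes in $H^2(X_\ell,X_b)$.

\begin{prop}\label{monodromy}
Let $\ell\in\cP\cap U$.
\begin{enumerate}[{\rm (a)}]
\item The monodromy of $H^2(X_\ell,X_b;\Z)$ around a line of kind {\rm (ii)} is trivial. Around a line of kind {\rm (i)}, it is a product of $m_x$ reflections $u\mapsto u-(u,\alpha_i)\alpha_i$. The $\alpha_i$ are integral classes whose Gram matrix is the Cartan matrix of $A_{m_x}$, and the forms $(\bullet,\alpha_i)$ are integral.
\item We have $H^2(X_\ell,\Q)=I\oplus N$, where $I$ is the image of $H^2(X,\Q)$ and $N$ is spanned by the monodromy translates of the $\alpha_i$. The space $N$ is of type $(1,1)$, positive definite, and without nonzero invariants.
\item The monodromy representation $N$ is absolutely irreducible, and its dimension $r$ satisfies
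\begin{equation}\label{rank}
r\ge n+3-\frac{12}{n+1}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(a) The $X_\ell$ are hypersurfaces of dimension $n+1$ in the smooth variety $X_P$. For a line of kind (ii), the singular locus has dimension at most $n-2$, so all Milnor fibers are 2-connected (\cite{KM}). The specialization map is then surjective in degree 2, and the monodromy is trivial.

Near a line of kind (i), the pencil has equation $t_n=t^2+s$. By~\eqref{local}, the degeneration is the product of $K$ with the smoothing of an $A_{m_x}$ surface singularity. Let $S_i$ be its vanishing spheres and let $\alpha_i$ be the class of $K\times S_i$. The monodromy is the product of the maps $u\mapsto u+(\int_{S_i}u)\alpha_i$. Since $\int_{S_i}\theta=0$, formula~\eqref{torus} gives $(u,\alpha_i)=-\int_{S_i}u$.

(b) The total space of the family of all the $X_\ell$ is the projective bundle $\P(f^*T_B)$ over $X$. By the invariant cycle theorem, $I$ is the space of invariants. The decomposition then follows from (a) and semisimplicity. Since $\Omega^1_B|_\ell\simeq\cO(-2)\oplus\cO(-1)^{n-1}$, the Leray spectral sequence gives
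\begin{equation}\label{hodge}
h^1(X_\ell,\cO)=0,\qquad h^2(X_\ell,\cO)=1.
\end{equation}
As $\sigma|_{X_\ell}\ne0$, the Hodge structure $N$ is of type $(1,1)$. Its elements vanish on $X_b$, so their product with $\lll$ is zero, and they are orthogonal to $I$. They are therefore primitive for the ample class $\theta+k\lll$, $k\gg0$, and positivity follows from the Hodge index theorem.

(c) Let $j\colon\ell\smallsetminus\Delta\to\ell$ be the inclusion. The fibers of $X_\ell\to\ell$ are irreducible, so the decomposition theorem gives
\begin{equation}\label{decomp}
H^2(X_\ell,\Q)\simeq\Q\lll\oplus H^1(\ell,j_*\V)\oplus\Q\theta.
\end{equation}
By~\eqref{eigen} and Lemma~\ref{disc}, the middle term has dimension $6(n+3)-4n$. Hence $r\ge2n+20-b_2(X)$, and~\eqref{b2} gives~\eqref{rank}.

By Lemma~\ref{irred} and Zariski's theorem, the intersection complex of $\V\otimes\C$ on $P$ is simple. The Radon transform of a simple perverse sheaf has at most one nonconstant simple constituent (\cite[Th\'eor\`emes~5.3 and~5.5]{Bry}). So the local system $H^1(\ell,j_*\V\otimes\C)$ on $P^\vee\cap U$ has at most one nonconstant irreducible constituent, which must be $N\otimes\C$.
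\end{proof}

The translates of the $\alpha_i$ therefore generate an irreducible root lattice $Q\subset N$ of type $A_r$, $D_r$, or $E_r$. We denote its weight lattice by $Q^*$. The monodromy group $W$ of $N$ is an irreducible subgroup of the Weyl group.

\subsection{Heights of sections}

The local sections of $\Lambda$ are closed forms, since their flows preserve $\sigma$. Hence $\cG\coloneqq T^*B/\Lambda$ is a holomorphic symplectic manifold over $B\smallsetminus Z$. There, the smooth locus of $f$ is a $\cG$-torsor. We identify $J_b\coloneqq G_b$ with $\Pic^0(X_b)$ by the principal polarization.

Let $\ell\in U$. The sections of $X_\ell\to\ell$ form a torsor under the group $\cG(\ell)$ of sections of $\cG$ over $\ell$, and each $v\in\cG(\ell)$ defines an automorphism $t_v$ of $X_\ell$. The group $\cG(\ell)$ is torsion-free. Indeed, a torsion section extends over $B\smallsetminus\Delta$ by Zariski's theorem. It then defines a birational translation $t$ of $X$ with $t^*\theta-\theta\in\Z\lll$, and this forces $t$ to be the identity.

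By~\eqref{hodge}, the map $v\mapsto t_v^*\theta-\theta$ identifies $\cG(\ell)$ with the group of classes in $\NS(X_\ell)$ that vanish on $X_b$, modulo $\Z\lll$. In particular, $H^2(X_\ell,\Z)$ is torsion-free. These classes lie in $\Q\lll\oplus N$, because $\NS(X)$ has rank 2. Projecting to $N$, we identify $\cG(\ell)$ with a lattice $N_\Z$ containing $Q$. We write $v_\lambda$ for the section that corresponds to $\lambda\in N_\Z$.

Let $\iota$ be the inversion of the smooth fibers that preserves their theta divisors. For a section $R$ of $X_\ell\to\ell$, define $\lambda(R)\in N$ by
\[
R-\iota R=v_{2\lambda(R)}.
\]
We have $\lambda(R+v_\mu)=\lambda(R)+\mu$.

\begin{prop}\label{height}
Every section $R$ of $X_\ell\to\ell$ satisfies
\[
\Theta\cdot R=\frac12\|\lambda(R)\|^2-\frac{n+7}4.
\]
\end{prop}

\begin{proof}
Locally over $B\smallsetminus\Delta$, write the fibers as $\C^n/(\Z^n+\tau\Z^n)$, in such a way that $\Theta$ is defined by Riemann's function $\vartheta(\tau,z)$ and $\iota(z)=-z$. The Hodge bundle is $T_B$. We define a metric on $\cH\coloneqq\cO_X(2\Theta)\otimes f^*\det(T_B)^{-1}$ by giving the section $1_{2\Theta}\otimes(dz_1\cdots dz_n)^{-1}$ the norm
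\[
|\vartheta(\tau,z)|^2\exp\bigl(-2\pi\,{}^t(\im z)(\im\tau)^{-1}(\im z)\bigr).
\]
By the theta transformation formula, this metric is well defined over $B\smallsetminus\Delta$. Its Chern form $\beta$ is semipositive, and the map $z\mapsto kz$ multiplies it by $k^2$.

Let $t$ be a coordinate on $\ell$ at a point $x\in\Delta$. We claim that a local generator of $\cH|_R$ has norm comparable to $|t|^{m_x/4}$. Let $z_R$ be the $z$-coordinate of $R$. Since $R-\iota R$ lifts near $x$ to a holomorphic section of $\Omega^1_B|_\ell$, the vector $z_R$ is the sum of such a section and of a half-period.

\emph{Nodes.} We can choose the first $n$ periods to form a frame of $\Omega^1_B$ near $x$, starting with the vanishing cycle. Then $\tau-\frac{\log t}{2\pi i}E_{11}$ is holomorphic, and $z_R=\frac\varepsilon2\tau e_1$ modulo holomorphic terms, with $\varepsilon\in\{0,1\}$. Since $\vartheta(\tau+E_{11},z)=\vartheta(\tau,z+\frac12e_1)$ and both $\Theta$ and $R$ are single-valued, we must have $\varepsilon=1$. The Fourier series of $\vartheta(\tau,z_R+w)$ then involves the powers $t^{k(k+1)/2}$. This function of $(t,w)$ is holomorphic and not divisible by $t$, so it is a local equation of $\Theta$. The exponential factor is comparable to $\exp(-\frac\pi2\im\tau_{11})$, hence to $|t|^{1/4}$.

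\emph{Cusps.} Set $t=s^6$ and choose a symplectic basis adapted to the plane of vanishing cycles. Then $\tau$ is holomorphic at $s=0$, where it defines a product $E\times A$, with $E$ an elliptic curve. The first period is the differential of $\oint u\,dv$, computed in Darboux coordinates, and by~\eqref{local} this function has leading term a nonzero multiple of $t_n^{5/6}$. So the first period has a simple pole in $s$, in the direction $dt_n$. The next $n-1$ periods are holomorphic and complete $dt_n$ to a frame. In coordinates $(w_1,w')$ on the pullback of $\Omega_B^1$, we thus have $z-z_R=(sw_1,w')$, with $z_R$ holomorphic.

The Galois group fixes $R$, rotates $E$, and preserves the limit theta divisor $(\{p\}\times A)\cup(E\times\Theta_A)$. Hence $z_R(0)\in\{p\}\times A$, and
\[
\vartheta\bigl(\tau,z_R+(sw_1,w')\bigr)=s\bigl(c\,w_1\vartheta_A(w')+g(w')\bigr)+O(s^2),
\]
where $c\ne0$ and $\vartheta_A$ is an equation of $\Theta_A$. A local equation of $\Theta$ is therefore $\vartheta/s$, and a generator of $\det(T_B)$ is $s^{-1}dz_1\cdots dz_n$. The exponential factor is bounded above and below, so the norm is comparable to $|s|^3=|t|^{1/2}$. This proves the claim.

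The Poincar\'e--Lelong formula and Lemma~\ref{disc} now give
\[
2\,\Theta\cdot R-(n+1)=\int_R\beta-\frac{6(n+3)}4.
\]
It remains to see that $\int_R\beta=\|\lambda(R)\|^2$. Set $v\coloneqq R-\iota R$. The section $R+kv$ has coordinate $(2k+1)z_R$, so the second difference of $k\mapsto\Theta\cdot(R+kv)$ is $4\int_R\beta$. Write $t_v^*\theta=\theta+u$ and $t_v^*u=u+c'\lll$. Then $t_{kv}^*\theta=\theta+ku+\binom k2c'\lll$, so this second difference is also $c'$. The top self-intersection of $t_{kv}^*\theta$ does not depend on $k$. Its coefficient of $k^2$ must vanish, which gives $c'=\|u\|^2=4\|\lambda(R)\|^2$.
\end{proof}

\begin{coro}\label{weight}
The ruling curves $R$ over a general line give a $W$-orbit of vectors $\lambda(R)$. Any element $\lambda_\Theta$ of this orbit satisfies
\[
\lambda_\Theta\in Q^*,\qquad\|\lambda_\Theta\|^2=\frac{n-1}2,\qquad|W\lambda_\Theta|\le n!.
\]
\end{coro}

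\begin{proof}
The ruling curves form an irreducible family, and their number over a general line is the degree of the Gauss map. The square of $\lambda_\Theta$ is given by~\eqref{ruling}. For any root $\alpha$, the number $(\lambda(R),\alpha)+1=\Theta\cdot(R+v_\alpha)-\Theta\cdot R$ is an integer.
\end{proof}

\subsection{Curves in the general fiber}\label{sec:curves}

For $\lambda\in N\smallsetminus\{0\}$, let $U_\lambda\to U$ be the connected covering with fiber $W\lambda$. Let $U_{\lambda,b}$ be its part over the lines through $b$, and let $\rho\colon C_\lambda\to\cP$ be the smooth completion of its part over $\cP$. Both are irreducible. When $\lambda\in N_\Z$, we have an evaluation map
\[
\phi_\lambda\colon U_{\lambda,b}\longrightarrow J_b,\qquad(\ell,\mu)\longmapsto v_\mu(b),
\]
and we let $Y_\lambda$ be the closure of its image. The (projectivized) conormal variety of $Y_\lambda$ lies in $J_b\times\P(T_bB)$. The first assertion below should be compared with \cite[Proposition~3.4]{FWZ2}.

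\begin{prop}\label{conormal}
Let $\lambda\in N_\Z\smallsetminus\{0\}$. The map $(\ell,\mu)\mapsto(v_\mu(b),T_b\ell)$ is birational from $U_{\lambda,b}$ onto the conormal variety of $Y_\lambda$. The map $\phi_\lambda$ is birational from $C_\lambda$ onto its image, and
\[
2g(C_\lambda)-2\ge|W\lambda|\dim(Y_\lambda)>0.
\]
\end{prop}

\begin{proof}
Over a dense open subset of $U_\lambda$, the sections $v_\mu$ define a holomorphic map from the universal line to $\cG$. A holomorphic 2-form on a $\P^1$-bundle comes from the base. Therefore,
\begin{equation}\label{kernel}
\text{the fibers of the universal line lie in the kernel of the pullback of $\sigma_\cG$.}
\end{equation}
Pairing the direction of a fiber with a variation of $(\ell,\mu)$ that keeps $b$ on $\ell$, we see that the image of $d\phi_\lambda$ in $\Omega_b$ annihilates $T_b\ell$. So $U_{\lambda,b}$ maps to the conormal variety, which is irreducible of dimension $n-1$. Distinct sections have distinct values at a general point, so this map is birational. Since $|W\lambda|>1$, the variety $Y_\lambda$ is not a point. The general fibers of the conormal variety over $Y_\lambda$ are linear subspaces of $\P(T_bB)$, so $C_\lambda$ maps birationally onto its image.

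Set $d\coloneqq\dim(Y_\lambda)$. Let $\widetilde Y$ be a resolution of the Nash blow-up of $Y_\lambda$. It carries a rank-$d$ locally free quotient $\cE$ of $T_bB\otimes\cO$, with an injection $\cE\to\Omega^1_{\widetilde Y}$. The projective bundle $\widetilde U$ of lines in the kernel of this quotient is a smooth model of $U_{\lambda,b}$. Let $h$ be the pullback of the hyperplane class of $\P(T_bB)$. Then
\[
K_{\widetilde U}=K_{\widetilde Y}+c_1(\cE)-(n-d)h,
\]
and the classes $h^{n-2}$ and $h^{n-1}$ push forward to $c_{d-1}(\cE)$ and $c_d(\cE)=|W\lambda|$. The divisor $K_{\widetilde Y}-c_1(\cE)$ is effective. Since $\cE$ is globally generated, we have $c_1(\cE)c_{d-1}(\cE)\ge c_d(\cE)$ (\cite[Example~12.1.7]{Ful}). By adjunction,
\[
2g(C_\lambda)-2=\bigl(K_{\widetilde U}+(n-2)h\bigr)h^{n-2}\ge2c_1(\cE)c_{d-1}(\cE)+(d-2)c_d(\cE)\ge d\,c_d(\cE).\qedhere
\]
\end{proof}

The constant in the next formula is the one that occurs in Kanev's construction of Prym--Tyurin varieties from Weyl group coverings (\cite{Kan}).

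\begin{prop}\label{class}
Let $\lambda\in Q^*\smallsetminus\{0\}$ and let $k$ be a positive integer such that $k\lambda\in Q$. There is a morphism $\psi\colon C_\lambda\to J_b$ with $k\psi=\phi_{k\lambda}$. It satisfies
\[
\psi_*[C_\lambda]=\kappa\,\frac{\theta^{n-1}}{(n-1)!},\qquad\text{where }\kappa\coloneqq\frac{|W\lambda|\,\|\lambda\|^2}r.
\]
\end{prop}

\begin{proof}
The point $v_{k\lambda}(b)$ is the restriction to $X_b$ of the line bundle with class $k\lambda$. A lift $u\in H^2(X_\ell,X_b;\Z)$ of $k\lambda$ amounts to a lift of this point to the universal cover of $\Pic^0(X_b)$. So if a loop $\gamma$ in $\cP\cap U$ fixes $\lambda$, its image by $\phi_{k\lambda}$ in $\pi_1(J_b)=H^1(X_b,\Z)$ is $\pm(\gamma u-u)$. Since $\lambda$ is a weight, Proposition~\ref{monodromy}(a) shows that $\gamma u-u$ is divisible by $k$ in $H^2(X_\ell,X_b;\Z)$. As $H^2(X_\ell,\Z)$ is torsion-free, it is also divisible by $k$ in $H^1(X_b,\Z)$. This proves that $\psi$ exists.

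Next, $\V$ has no nonzero invariants, and hence by duality no coinvariants, on any line of $\cP$. For lines in $U$, this is Zariski's theorem. For lines of kind (i), it follows because $T_x$ and $T_x^2$ have the same invariants. On a line of kind (ii), invariants would give a constant abelian subscheme, so that sections would move. But by Proposition~\ref{codim2}(a), a section has normal bundle $\Omega^1_B|_\ell$ in $X_\ell$, so it is rigid.

Let $\pi\colon\cX\to\cP$ be the blow-up of $X_P$ along $X_b$. Its exceptional divisor $i\colon X_b\times\cP\to\cX$ has normal bundle $\cO_\cP(-1)$. For $\omega,\eta\in H^1(X_b,\Q)$, we thus have
\[
\frac1{(n-1)!}\int_\cX i_*\omega\cdot i_*\eta\cdot\theta^{n-1}=-\langle\omega,\eta\rangle,\qquad\text{where }\langle\omega,\eta\rangle\coloneqq\frac1{(n-1)!}\int_{X_b}\omega\eta\theta^{n-1}.
\]
The restriction of $i_*\omega$ to any fiber $X_\ell$ of $\pi$ comes from $H^2_c(\ell\smallsetminus\Delta,\V)$, which we just showed to be zero. So $i_*\omega$ defines a class in $H^1(\cP,R^2\pi_*\Q)$. Let $c(\omega)$ be its image in $H^1(\cP,j_*N)$, where $j$ now denotes the inclusion of $\cP\cap U$. The Leray spectral sequence is multiplicative and $H^1(\cP,I)=0$, so $c(\omega)\cup c(\eta)=\pm\langle\omega,\eta\rangle$.

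By Schur's lemma, $\sum_{\mu\in W\lambda}(u,\mu)(u',\mu)=\kappa\,(u,u')$ for all $u,u'\in N$. The map $j_*N\to\rho_*\Q$ given by $u\mapsto((u,\mu))_\mu$ therefore sends $c(\omega)$ to a class $c_\lambda(\omega)\in H^1(C_\lambda,\Q)$ such that
\[
\int_{C_\lambda}c_\lambda(\omega)c_\lambda(\eta)=\pm\kappa\,\langle\omega,\eta\rangle.
\]
Over the affine curve $C^0\coloneqq\rho^{-1}(U)$, the tautological section $\mu$ of $R^2\pi_*\Q$ lifts to a class on $\cX\times_\cP C^0$. The class $c_\lambda(\omega)|_{C^0}$ is, up to sign, the integral of $i_*\omega\cdot\mu\cdot\theta^{n-1}/(n-1)!$ along the fibers. It is computed on $X_b\times C^0$, where the mixed K\"unneth component of $\mu$ is $\psi_*$. So its value on a loop $\gamma$ is $\pm\langle\omega,\psi_*\gamma\rangle$. The last display thus says that $\psi_*[C_\lambda]$ is $\pm\kappa$ times the minimal class, and the sign is positive because the cycle is effective.
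\end{proof}

\section{The case of a classical root system}

\subsection{Case where $Q$ is of type $A$}\label{sec:A}

\begin{prop}\label{typeA}
If $Q$ is of type $A_r$, conclusion {\rm (a)} of Theorem~\ref{structure} holds.
\end{prop}

\begin{proof}
Let $\omega_1$ be the first fundamental weight and set $\lambda\coloneqq(r+1)\omega_1\in Q$. Since $N$ has no invariants, $W$ is transitive on the $r+1$ weights of the standard representation. Their square is $r/(r+1)$, so $\kappa=1$ for $\omega_1$. By Propositions~\ref{conormal} and~\ref{class} and Matsusaka's criterion, $C_\lambda$ has genus $n$ and $\psi$ identifies $J_b$ with its polarized Jacobian. By~\eqref{rank}, we have $r+1\ge n$, so Proposition~\ref{conormal} gives $\dim(Y_\lambda)=1$.

As $b$ varies, the curves $Y_\lambda$ sweep out an irreducible subvariety $\cC\subset\cG$ of dimension $n+1$. For a general point $z\in\cC$ over $b$, let $P_z\subset B$ be the hyperplane through $b$ with conormal line $T_zY_\lambda$. By Proposition~\ref{conormal}, a general line in $P_z$ through $b$ carries a section $v_\mu\subset\cC$ through $z$. By~\eqref{kernel}, these sections are tangent to the kernel of $\sigma_\cG|_\cC$. This kernel thus has rank at least $n-1$, and exactly $n-1$ since $\cC$ cannot be isotropic. The closure of its leaf through $z$ is swept out by these sections, so it is algebraic and maps birationally onto $P_z$.

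Let $S$ be a smooth projective surface that birationally parametrizes the leaves. After blowing up, $z\mapsto P_z$ defines a morphism $\phi\colon S\to B^\vee$, and $\cC$ is birational over $B$ to the universal hyperplane section of $S$. A general hyperplane section $C=\phi^{-1}(b^\perp)$ is the normalization of $Y_\lambda$. The map $\phi|_C$ is its Gauss map, which is the canonical map. Hence $C^2=2n-2$ and $K_S\cdot C=0$.

We have $H^1(S,\Q)=0$ because $\V$ has no invariants. The Hodge structure $H^1(\ell,j_*\V)$ embeds in the second cohomology of a blow-up of $S$, so $p_g(S)>0$ by~\eqref{hodge} and~\eqref{decomp}. Since $C$ is nef and big and $K_S\cdot C=0$, the Hodge index theorem shows that the minimal model of $S$ has trivial canonical class and that $C$ descends to it. This model is a K3 surface, on which $|C|$ has dimension $n$, so $B=|C|$.

Finally, $(X_b,\Theta_b)$ and $(\Pic^{n-1}(C),W_{n-1})$ are torsors under the same principally polarized abelian variety, each equipped with a theta divisor. There is a unique isomorphism of torsors that matches these divisors. These isomorphisms give the required birational map.
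\end{proof}

\subsection{Case where $Q$ is of type $D$}\label{sec:D}

\begin{prop}\label{typeD}
The lattice $Q$ is not of type $D_r$ with $r\ge4$.
\end{prop}

\begin{proof}
Assume that it is, with roots $\pm e_i\pm e_j$. We have $r>n$: this is clear for $n\le3$ and follows from~\eqref{rank} for $n\ge4$. Since $W$ is irreducible, the orbit of $e_1$ consists of all the vectors $\pm e_i$, so $\kappa=2$. Set $\widetilde C\coloneqq C_{e_1}$ and let $C$ be its quotient by $\mu\mapsto-\mu$. By Proposition~\ref{monodromy}(a), each nontrivial local monodromy is, after changing the signs of some $e_i$, a transposition or a 3-cycle of the $e_i$. Hence $\widetilde C\to C$ is \'etale.

The map $\psi^*\colon J_b\to J(\widetilde C)$ lands in the Prym variety and pulls back the canonical polarization to $2\theta$. It therefore pulls back the principal polarization of the Prym variety to $\theta$, so $J_b$ is a polarized direct factor of the Prym variety.

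We now use \cite[Section~7]{Mum}. If $C$ is hyperelliptic, the Prym variety is the product of the Jacobians of the quotients of $\widetilde C$ by two involutions. By Lemma~\ref{irred}, $J_b$ is one of these factors. Then $2\psi=\phi_{2e_1}$ is invariant under the corresponding involution, contradicting Proposition~\ref{conormal}. So $C$ is not hyperelliptic. The Prym variety is then indecomposable, hence equal to $J_b$, and $g(\widetilde C)=2n+1$.

Proposition~\ref{conormal} gives $4n\ge2r\dim(Y_{2e_1})$, so $Y_{2e_1}$ is a curve. Its Gauss map is given by the pullback of the Prym-canonical system of $C$, which has no base points since $C$ is not hyperelliptic. Its conormal variety therefore has degree $4n$ over $\P(T_bB)$. This degree is also $2r$, so $r=2n$.

The weights of $D_{2n}$ that are not in $\Z^{2n}$ have square at least $n/2$. By Corollary~\ref{weight}, the vector $\lambda_\Theta$ lies in $\Z^{2n}$ and has at most $(n-1)/2$ nonzero coordinates. Thus $Y_{2\lambda_\Theta}$ is contained in a sum of at most $(n-1)/2$ curves. But it is the image of $\Theta_b$ by the finite map $y\mapsto y-\iota y$, so it has dimension $n-1$. This is a contradiction.
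\end{proof}

\section{The case of an exceptional root system}\label{sec:E}

We assume in this section that $Q$ is of type $E_6$, $E_7$, or $E_8$.

\begin{lemm}\label{five}
We have $n=5$ and $\lambda_\Theta$ is a root.
\end{lemm}

\begin{proof}
By~\eqref{rank}, we have $n\le6$, so $\|\lambda_\Theta\|^2\in\{\frac12,1,\frac32,2,\frac52\}$. The squares of the elements of $Q$ are even. Those of the elements of $Q^*\smallsetminus Q$ lie in $\frac43+2\Z$ for $E_6$ and in $\frac32+2\Z$ for $E_7$, and $E_8$ is unimodular. It only remains to exclude the case where $n=4$ and $\lambda_\Theta$ is a minimal vector of $E_7^*$.

Two nonproportional minimal vectors of $E_7^*$ have product $\pm\frac12$. The orbit $W\lambda_\Theta$ is symmetric because $\iota$ preserves the ruling. If $d$ is its cardinality, Schur's lemma gives
\[
2\cdot\frac94+\frac{d-2}4=\sum_{\mu\in W\lambda_\Theta}(\lambda_\Theta,\mu)^2=\frac d7\cdot\frac94,
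\]
so $d=56>4!$. This contradicts Corollary~\ref{weight}.
\end{proof}

\begin{prop}\label{typeE}
Conclusion {\rm (b)} of Theorem~\ref{structure} holds.
\end{prop}

\begin{proof}
Over a general line, translate a ruling curve $R$ by $v_{-\lambda(R)}$. We obtain a section $R_0$ with $\lambda(R_0)=0$, so that $\iota R_0=R_0$ and, by Proposition~\ref{height}, $\Theta\cdot R_0=-3$. The fixed locus of $\iota$ is a finite \'etale covering of $B\smallsetminus\Delta$, and its components remain irreducible over a general line. So $R_0$ is the restriction of a rational section $s$ of $f$.

This section is regular in codimension 1, with conormal bundle $T_B$, and $s^*\cO_X(\Theta)\simeq\cO_B(-3)$. Let $\mu$ be the multiplicity of $\Theta$ along $s(B)$. The leading term of the equation of $\Theta$ is a nonzero element
\[
F\in H^0\bigl(B,(\operatorname{Sym}^\mu T_B)(-3)\bigr).
\]
Write $B=\P(V_6)$. By the Euler sequence, this space is zero for $\mu<3$ and equals $\operatorname{Sym}^3V_6$ for $\mu=3$.

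By a theorem of Casalaina-Martin (\cite[Theorem~3 and Section~2.2]{CM}), the theta divisor of an indecomposable principally polarized abelian fivefold has multiplicity at most 3 everywhere, and it has a triple point only if the fivefold is a hyperelliptic Jacobian or the intermediate Jacobian of a smooth cubic threefold. Hence $\mu=3$ and $J_b$ is of one of these two kinds.

In the hyperelliptic case, let $y$ run through a general fiber of the Gauss map. The points $y-\iota y$ are the sums $\sum_{i=1}^4\pm(p_i-\bar p_i)$, for four fixed pairs of conjugate points on the curve. They generate a group of rank at most 4. But they include the points $v_{2\lambda}(b)$, for $\lambda\in W\lambda_\Theta$. For $b$ very general on $\ell$, evaluation at $b$ is injective on $\cG(\ell)$, so these points generate a group of rank $r\ge6$. This case is therefore excluded.

So $J_b$ is the intermediate Jacobian of a smooth cubic threefold, which is the projectivized tangent cone to $\Theta_b$ at its triple point (\cite{Bea}). The form $F$ defines a cubic fourfold $Y\subset B^\vee$, and this tangent cone is the hyperplane section $Y_b\coloneqq Y\cap b^\perp$. In particular, $Y$ has at most isolated singularities. There are exactly two polarized isomorphisms $J_b\simeq J(Y_b)$ that induce the identity on $Y_b$, and they are opposite. They define a rank-one local system $\epsilon$, with monodromy in $\{\pm1\}$, on a dense open subset of $B$.

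It remains to show that $Y$ is smooth and $\epsilon$ is trivial. Let $T'_x$ be the local monodromies of $H^3(Y_b,\Q)$ along a general line $\ell$. For each singular point $p$ of $Y$, let $\mu_p$ and $\mu'_p$ be the Milnor numbers of $Y$ and of a general hyperplane section through $p$. By the Pl\"ucker--Teissier formula (\cite[Section~1.2.3]{Dol}), the singular members of the pencil are $48-\sum_p(\mu_p+\mu'_p)$ cubics with one node, and one cubic through each point $p$. The rank of $T'_x-1$ is at most the Milnor number of the member, so
\[
\sum_x\rk(T'_x-1)\le48-\sum_p\mu_p.
\]
Where $\epsilon$ is unramified, $T'_x=T_x$. Where it is ramified, $T'_x=-T_x$, and~\eqref{eigen} gives $\rk(T'_x-1)=10>\rk(T_x-1)$. Since $\sum_x\rk(T_x-1)=48$ by Lemma~\ref{disc}, the cubic $Y$ is smooth and $\epsilon$ is unramified along $\ell$, hence trivial. As $f$ has a rational section, the proposition follows.
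\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Theorem~\ref{structure} is the combination of Propositions~\ref{typeA}, \ref{typeD}, and~\ref{typeE}. To deduce Theorem~\ref{main}, we use the following results.
\begin{enumerate}[{\rm (R1)}]
\item On a \hk\ manifold, a nef line bundle with nonzero isotropic class is semi-ample and defines a Lagrangian fibration (\cite[Theorem~1.2]{EM}, \cite{OA1}).
\item The normal projective base of a Lagrangian fibration of a projective \hk\ manifold is $\P^n$ (\cite{OA2}; see also \cite{Liu}).
\item For a Lagrangian fibration $f\colon X\to\P^n$, the class of $f^*\cO(1)$ is primitive (\cite[Theorem~1.1 and the discussion following it]{KOS}, \cite{KV}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}]
The two deformation types carry suitable classes by \cite[Section~3.3]{DHMV}. Conversely, let $\lll$ and $\mm$ be given; we may assume $n\ge2$. They span a saturated sublattice of signature $(1,1)$ (\cite[Remark~2.3]{DHMV}). By the surjectivity of the period map and the projectivity criterion (\cite{Huy1}), we may deform $X$ so that it is projective and $\NS(X)=\Z\lll\oplus\Z\mm$. Changing both signs if necessary, we may assume that $\lll$ lies in the closure of the positive cone.

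The reflections in the prime exceptional divisors generate a group of isometries of $H^2(X,\Z)$ that acts on the positive cone of $\NS(X)$ with the closed movable cone as a fundamental domain (\cite[Section~6]{Mar2}). This action is through a finite group, since $\NS(X)$ has only four primitive isotropic vectors. Applying one of these isometries to $\lll$ and $\mm$, which preserves the hypotheses by the Fujiki relation, we may assume that $\lll$ lies in the closed movable cone.

On a very general small deformation of $(X,\lll)$, the Picard group is $\Z\lll$ and $\lll$ is nef (\cite[Proposition~3.2]{Huy2}). By (R1), Baire's theorem, and semicontinuity, a multiple of $\lll$ is effective on $X$. An effective class in the closed movable cone is nef on some birational \hk\ model (\cite[Theorem~1.2]{MZ}), and birational \hk\ manifolds are deformation equivalent (\cite[Theorem~4.6]{Huy1}). By (R1), (R2), and (R3), we may therefore assume that $X$ satisfies the hypotheses of Theorem~\ref{structure}.

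In case (b) of that theorem, the family of intermediate Jacobians has a \hk\ compactification of $\OG$ type (\cite{LSV}, and \cite{Sac} for an arbitrary smooth cubic), and we are done.

In case (a), write the class of the linear system as $C=kC_0$, with $C_0$ primitive. Then $X$ is birational to the moduli space $M$ of sheaves on the K3 surface with Mukai vector $(0,C,C^2)$, semistable for a generic polarization. By \cite{KLS,PR}, there are three possibilities.
\begin{itemize}
\item If $k=1$, the space $M$ is a manifold of $\KK^{[n]}$ type.
\item If $k=C_0^2=2$, it has a symplectic resolution of $\OG$ type.
\item Otherwise, it is a singular, locally factorial, terminal symplectic variety.
\end{itemize}
The last case is impossible, because a projective $\Q$-factorial terminal symplectic variety birational to a \hk\ manifold is smooth (\cite{Nam}, \cite[Section~6]{GLR}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{numerical}]
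The existence of $\lll$ and $\mm$ depends only on the numerical type, and the second Betti number distinguishes $\KK^{[5]}$ from $\OG$.
\end{proof}

\section{Further results}\label{sec:further}

Theorem~\ref{main} also describes the equality case in a lower bound for the Fujiki constant $c_X$, normalized by $\int_X\alpha^{2n}=c_Xq_X(\alpha)^n$.

\begin{coro}
Let $X$ be a \hk\ manifold of dimension $2n$ whose lattice $H^2(X,\Z)$ contains an isotropic class of divisibility $1$. Either $X$ is of $\KK^{[n]}$ or $\OG$ deformation type and $c_X=(2n-1)!!$, or $c_X\ge2\,(2n-1)!!$.
\end{coro}

\begin{proof}
If $q_X(\lll)=0$ and $q_X(\lll,\mm)=1$, the Fujiki relation gives $c_X=a\,(2n-1)!!$, and $a$ is a positive integer.
\end{proof}

One would like to classify all \hk\ manifolds with an isotropic class, whatever the value of $a$. Our method does not give this. When $a>1$, Lemma~\ref{degree} no longer restricts the singular fibers enough to prove Propositions~\ref{codim1} and~\ref{codim2}, and Matsusaka's criterion is not available.

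\end{document}
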